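\documentclass[11pt,a4paper]{amsproc}
\usepackage[T1]{fontenc}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Tr}{\operatorname{Tr}}
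\setlist{nosep,leftmargin=2.4em}

\title{The Baum--Connes conjecture for Gromov's monster groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Gromov's random monster groups, the original counterexamples to the
Baum--Connes conjecture with coefficients, satisfy the Baum--Connes conjecture with
trivial coefficients, as do all their subgroups. The main tool is a deterministic
estimate: a geometric small cancellation quotient of a hyperbolic group almost
preserves reduced operator norms, whatever the number and size of the relators,
provided that the relators have few symmetries. We combine it with an assembly
theorem for lacunary hyperbolic groups which needs only subexponential decay along
a sequence of radii. In an appendix we construct a finitely presented group which
weakly contains an expander and satisfies the Baum--Connes conjecture.
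\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The subject of this paper is the assembly map of the random groups which Gromov
built in order to place expanders in a Cayley graph \cite{Gro03,AD08}.
Higson--Lafforgue--Skandalis \cite{HLS02} showed that these groups violate the
Baum--Connes conjecture with coefficients. Later work analysed this failure in
detail \cite{WY12,FS14,BGW16}, but left open whether the groups satisfy the
conjecture itself. No general principle can decide this, since the conjecture
without coefficients is now known to fail for other groups built from expanders
\cite{OAI26}. We show that Gromov's groups satisfy it.

The closest earlier result is due to Alekseev--Finn-Sell \cite{AFS26}, continuing a
programme announced in \cite{FS19}. They prove that assembly is injective for every
lacunary hyperbolic group. They prove surjectivity under two further hypotheses:
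rapid decay, and a growth condition on injectivity radii whose rate comes from a
compactness argument. They verify both for graphical small cancellation groups
defined by a specially refined version of Osajda's labelling \cite{Osa20}.

Gromov's groups are of a different kind. Each graph is labelled uniformly at
random, and small cancellation holds only over the hyperbolic group defined by the
preceding graphs. The limit may have property (T), and it is not quasi-isometric to
any infinitely presented graphical small cancellation group \cite{GS21}. The
diagrammatic proof of rapid decay in \cite{AFS26} does not apply to it.

We avoid rapid decay by following operator norms from one quotient to the next.
Let $\Gamma$ be a $\delta$-hyperbolic group with marking $S$, and let
$\pi\colon\Gamma\to\bar\Gamma$ be the quotient by a relation family $\cQ$ in the
sense of geometric small cancellation theory (Definition~\ref{def:family}). Write
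$T$ for the length of the shortest relation, $\Delta$ for the length of the longest
piece, and $s$ for the largest order of the symmetry group of a relator. Put
\begin{equation}\label{eq:eps}
 \eps(\cQ)=\frac{\delta\log(2|S|+1)+\log(sT)}{T}.
\end{equation}
We write $\|f\|_\Gamma$ for the norm in $C^*_r\Gamma$.

\begin{introtheorem}[Theorem~\ref{thm:comparison}]\label{i:comparison}
There are universal constants $\lambda_0,c_0>0$ with the following property. If
$\max\{\Delta,\delta\}\le\lambda_0T$, then every nonnegative function $f$ on $\Gamma$
supported in the ball of radius $r\le c_0T/2$ satisfies
\[
 \|\pi f\|_{\bar\Gamma}\le\exp\bigl(12c_0^{-1}\eps(\cQ)\,r\bigr)\,\|f\|_\Gamma .
\]
\end{introtheorem}

The number of relators and their diameters do not enter the bound. Nor does the
length of the pieces, which in Gromov's construction is only bounded by a fixed
fraction of $T$. One consequence is that small cancellation quotients converge
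strongly to $\Gamma$ (Corollary~\ref{cor:strong}).

The errors in Theorem~\ref{i:comparison} can be summed along a sequence of
quotients. The limit then has \emph{zero lower decay rate} in the sense of
Ma--Tiwari--Yu \cite{MTY26}: the rapid decay inequality holds with constant
$e^{o(r)}$ along some sequence of radii. This is enough for assembly.

\begin{introtheorem}[Theorem~\ref{thm:assembly}]\label{i:assembly}
If a lacunary hyperbolic group has zero lower decay rate, then all its subgroups
satisfy the Baum--Connes conjecture.
\end{introtheorem}

In particular the growth condition on injectivity radii can be deleted from
\cite[Theorem~4]{AFS26}. The two theorems together give a criterion which involves
only small cancellation data.

\begin{introtheorem}[Theorem~\ref{thm:limit}]\label{i:limit}
Let $G$ be the limit of hyperbolic groups $G_0\to G_1\to\cdots$, where $G_{m+1}$ is
the quotient of $G_m$ by a family $\cQ_m$ as in Theorem~\ref{i:comparison}. If
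$\sum_m\eps(\cQ_m)<\infty$, then all subgroups of $G$ satisfy the Baum--Connes
conjecture.
\end{introtheorem}

Gromov's construction starts from a non-elementary torsion-free hyperbolic group
and an expander of large girth. One subdivides the edges sufficiently often, passes
to a sufficiently sparse subsequence, labels the edges at random, and kills the
labels of closed paths (Construction~\ref{constr:monster}).

\begin{introtheorem}[Theorems~\ref{thm:monster} and~\ref{thm:fp}]\label{i:monster}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item With probability arbitrarily close to one, Gromov's random monster group and
all its subgroups satisfy the Baum--Connes conjecture.
\item There is a finitely presented torsion-free group which weakly contains an
expander and satisfies the Baum--Connes conjecture.
\end{enumerate}
\end{introtheorem}

Thus the groups which first disproved the conjecture with coefficients also
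separate it from the conjecture without coefficients. We do not prove that they
have rapid decay, since our estimates only treat radii lying between the scales of
consecutive graphs.

\subsection*{Appendices}
Appendix~\ref{app:random} verifies the small cancellation condition for random
labellings. The argument is that of Gromov and Arzhantseva--Delzant. It is included
because we need the condition with the constant $\lambda_0$ and with $s=1$.
Appendix~\ref{app:fp} proves Theorem~\ref{i:monster}(ii).

\subsection*{Conventions}
A marking is a finite list $S$ of generators, preserved by all quotient maps. Put
$q=2|S|+1$, so that a ball of radius $r$ has at most $q^r$ elements. A group
homomorphism and the induced map of group rings are denoted by the same letter.
The Baum--Connes conjecture for $G$ asserts that
$\mu_r\colon K^{\mathrm{top}}_*(G)\to K_*(C^*_rG)$ is an isomorphism in both degrees.

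A metric space is $\delta$-hyperbolic if its Gromov products satisfy
$(x|z)_t\ge\min\{(x|y)_t,(y|z)_t\}-\delta$. If it is geodesic, then
\begin{equation}\label{eq:product}
 d(t,[x,y])\le(x|y)_t+2\delta .
\end{equation}
A marked group is $\delta$-hyperbolic if its Cayley graph is, and for groups we
always take $\delta\ge1$. The closed $r$-neighbourhood of a set $Y$ is $Y^{+r}$.
A group \emph{weakly contains} an expander $(\Theta_m)$ if there are uniformly
Lipschitz maps from the vertex sets $V(\Theta_m)$ to the group whose largest fibres
have size $o(|V(\Theta_m)|)$.

\subsection*{Sources of the ideas}
The division into short and long displacements in Lemma~\ref{lem:core}, and the
resulting inequality for the optimal constant, are adapted from the compression
estimate in \cite[Appendix~B]{AFS26}. Lemma~\ref{lem:anchors} is modelled on the
usual proof of property A for hyperbolic groups. Champetier \cite{Cha93} and
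Ollivier \cite{Oll05} proved stability of the spectral radius of simple random walk
for small cancellation and random quotients. Taking powers to obtain strong
convergence from rapid decay is familiar from \cite{LM22}. Lemma~\ref{lem:onto} is
the surjective half of \cite[Theorem~1.6]{MTY26}, reproved here to include
subgroups. Passing to a limit of hyperbolic groups was done for $\ell^1$-algebras by
Bartels--Echterhoff--L\"uck \cite{BEL08}.

\section{Decay rates and assembly}\label{sec:decay}

\subsection{Elementary norm estimates}
For $f\in\C\Gamma$ we have
$\|f\|_2\le\|f\|_\Gamma\le\||f|\|_\Gamma\le\|f\|_1$. The norm of a matrix with
nonnegative entries is monotone in those entries. We also use the moment formula
\begin{equation}\label{eq:moments}
 \|x\|_\Gamma=\sup_n\tau\bigl((x^*x)^n\bigr)^{1/2n}\qquad(x\in M_d(\C\Gamma)),
\end{equation}
where $\tau$ is the normalised canonical trace. It has two consequences. First,
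$\|f\|_\Gamma\le\|\pi f\|_{\bar\Gamma}$ for $f\ge0$ and any quotient
$\pi\colon\Gamma\to\bar\Gamma$. Second, if $G=\varinjlim G_k$, then each moment of a
fixed element stabilises, so that its images satisfy
\begin{equation}\label{eq:lsc}
 \|x\|_G\le\liminf_k\|x\|_{G_k}.
\end{equation}

\begin{definition}[{\cite[Definition~1.2]{MTY26}}]
Let $M_G(r)$ be the least constant such that $\|f\|_G\le M_G(r)\|f\|_2$ for all $f$
supported in the ball of radius $r$. The group $G$ has \emph{zero lower decay rate}
if $\liminf_{r\to\infty}r^{-1}\log M_G(r)=0$.
\end{definition}

We need rapid decay for hyperbolic groups with an explicit constant. The proof is
the one in \cite[Proposition~1.7]{CR05}.

\begin{lemma}\label{lem:rd}
If $\Gamma$ is $\delta$-hyperbolic, then
$M_\Gamma(r)\le\bigl((r+1)q^{7\delta}\bigr)^{3/2}$.
\end{lemma}
\begin{proof}
Put $I(x,y)=\{m\in\Gamma:(x|y)_m\le\delta+1,\ d(x,m)\le r\}$. By
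\eqref{eq:product},
\[
 |I(x,y)|\le(r+3\delta+3)q^{3\delta+2}\le(r+1)q^{7\delta}=:n.
\]
Let $|a|\le r$ and $z\in\Gamma$. At the point $t\in[1,a]$ with $d(1,t)=(a|z)_1$,
the products $(1|z)_t$ and $(a|z)_t$ are equal. Since $(1|a)_t=0$, both are at most
$\delta$. A vertex $m$ of $[1,a]$ nearest to $t$ therefore lies in
$I(1,a)\cap I(a,z)\cap I(1,z)$.

Let $f,g,h\ge0$ be finitely supported, with $f$ supported in the ball of radius
$r$. Define a matrix $A_f$ by $A_f(u,v)=f(u^{-1}v)$ if $1\in I(u,v)$, and
$A_f(u,v)=0$ otherwise. Define $A_g,A_h$ in the same way. Then
$\|A_f\|_{\mathrm{HS}}\le\sqrt n\,\|f\|_2$, and likewise for $g$ and $h$.
Translating each triangle $(1,a,z)$ by $m^{-1}$ gives
\[
 \sum_{a,z}f(a)g(a^{-1}z)h(z)\le\Tr(A_fA_gA_h^*)\le n^{3/2}\|f\|_2\|g\|_2\|h\|_2.
 \qedhere
\]
\end{proof}

\subsection{Unconditional completions}
An \emph{unconditional completion} of $\C\Lambda$ is its completion in an algebra
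norm for which $|f|\le|f'|$ implies $\|f\|\le\|f'\|$. One example is
$\ell^1\Lambda$. Another is the completion $\cA(\Lambda)$ in the norm
$\||f|\|_\Lambda$, which maps contractively to $C^*_r\Lambda$.

\begin{lemma}\label{lem:onto}
If $G$ has zero lower decay rate and $\Lambda\le G$, then
$K_*(\cA(\Lambda))\to K_*(C^*_r\Lambda)$ is surjective.
\end{lemma}
\begin{proof}
Choose $r_j\to\infty$ with $\log M_G(r_j)=o(r_j)$. Let $x\in M_d(\C\Lambda)$ be
supported in the ball of radius $r\ge1$ of $G$, and put $k_j=\lfloor r_j/r\rfloor$.
Reduced norms in $\Lambda$ and in $G$ agree, so each entry $y$ of $x^{k_j}$ satisfies
\[
 \||y|\|_\Lambda\le M_G(r_j)\|y\|_2\le M_G(r_j)\|x\|_\Lambda^{k_j}.
\]
Hence the spectral radius of $x$ in $M_d(\cA(\Lambda))$ is at most $\|x\|_\Lambda$.

Given a projection over $C^*_r\Lambda$, approximate it closely by
$x\in M_d(\C\Lambda)$ with $\|x^2-x\|_\Lambda<1/4$. Then the spectrum of $x$ in
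$M_d(\cA(\Lambda))$ misses the line $\operatorname{Re}z=1/2$. The Riesz idempotent
for the right half-plane maps to the class of the given projection.

Given an invertible $u$, approximate $u$ and $u^{-1}$ closely by
$x,y\in M_d(\C\Lambda)$. Then $1-xy$ and $1-yx$ have spectral radius less than $1$
in $M_d(\cA(\Lambda))$. So $x$ is invertible there, and its class maps to $[u]$.
\end{proof}

Recall that $G$ is \emph{lacunary hyperbolic} if it is the limit of marked
surjections of $\delta_m$-hyperbolic groups $G_m$ such that $\delta_m=o(\ell_m)$,
where $\ell_m$ is the length of a shortest nontrivial element of $\ker(G_m\to G)$
\cite{OOS09}. We collect the results on assembly that we use.

\begin{theorem}\label{thm:inputs}
Let $\Lambda$ be a countable group.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each unconditional completion $\cA$ of $\C\Lambda$ has an assembly map
$\mu_\cA\colon K^{\mathrm{top}}_*(\Lambda)\to K_*(\cA)$. If the norm of $\cA$ is at
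most the $\ell^1$-norm, then $\mu_\cA$ is the composite of $\mu_{\ell^1}$ with the
map induced by $\ell^1\Lambda\to\cA$. The maximal and reduced assembly maps factor
through $\mu_{\ell^1}$ in the same way \cite[\S\S1.5, 1.7]{Laf02}.
\item If $\Lambda$ is a subgroup of a hyperbolic group, then $\mu_\cA$ is an
isomorphism for every unconditional completion $\cA$
\cite[Th\'eor\`eme~0.0.2]{Laf02}, \cite{MY02}.
\item The maximal assembly map is natural for all homomorphisms of countable groups
\cite[Part~II]{MV03}.
\item For a lacunary hyperbolic group the reduced assembly map is injective with
all separable coefficients \cite[Theorem~2]{AFS26}.
\end{enumerate}
\end{theorem}

\subsection{The assembly theorem}
The freedom to choose the completion in (ii) lets us apply it to a norm pulled back
from the limit group. For this norm, passing to the limit is a contraction.

\begin{theorem}\label{thm:assembly}
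Let $G$ be lacunary hyperbolic with zero lower decay rate. Then every subgroup
$\Lambda\le G$ satisfies the Baum--Connes conjecture.
\end{theorem}
\begin{proof}
The assembly map of $\Lambda$ identifies with that of $G$ with coefficients in
$C_0(G/\Lambda)$ \cite{CE01}. It is injective by Theorem~\ref{thm:inputs}(iv).

Let $\Lambda_m\le G_m$ be the preimage of $\Lambda$, with quotient maps
$\pi_m\colon\Lambda_m\to\Lambda$ and $\pi_{mk}\colon\Lambda_m\to\Lambda_k$. Let
$\cA_m$ be the completion of $\C\Lambda_m$ in the norm
\[
 \|f\|_{(m)}=\bigl\|\pi_m|f|\bigr\|_\Lambda .
\]
This norm lies between $\|f\|_2$ and $\|f\|_1$. It is monotone in $|f|$, and it is
submultiplicative because $|f*f'|\le|f|*|f'|$. So $\cA_m$ is an unconditional
completion.

Since $|\pi f|\le\pi|f|$ for every homomorphism $\pi$, the maps $\cA_m\to\cA_k$ and
$\cA_m\to\cA(\Lambda)$ are contractive. The latter have dense image. Let
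$f\in\C\Lambda_m$. Elements of its support which are identified in $\Lambda$ are
already identified in $\Lambda_k$ for large $k$, and then
$\|\pi_{mk}f\|_{(k)}=\||\pi_mf|\|_\Lambda$. Thus $\cA(\Lambda)$ is the inductive
limit of the Banach algebras $\cA_m$, and
$K_*(\cA(\Lambda))=\varinjlim K_*(\cA_m)$.

Now take $y\in K_*(C^*_r\Lambda)$. By Lemma~\ref{lem:onto} it comes from some
$K_*(\cA_m)$. By Theorem~\ref{thm:inputs}(i) and (ii), it is therefore the image of
$\mu_{\ell^1}(x)$ under $\ell^1\Lambda_m\to C^*_r\Lambda$, for some
$x\in K^{\mathrm{top}}_*(\Lambda_m)$. This homomorphism factors through
$C^*_{\max}\Lambda_m\to C^*_{\max}\Lambda$. Parts (i) and (iii) give
$y=\mu_r(\pi_{m*}x)$.
\end{proof}

\section{Operator norms in small cancellation quotients}\label{sec:sc}

\subsection{Geometric small cancellation}
We use the theory of Delzant--Gromov \cite{DG08} in Coulon's formulation
\cite{Cou14}. Let $\Gamma$ be a $\delta$-hyperbolic marked group with Cayley graph
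$X$. A subset $Y\subseteq X$ is \emph{$\alpha$-quasi-convex} if
$d(x,Y)\le(y|y')_x+\alpha$ for all $x\in X$ and $y,y'\in Y$. It is \emph{strongly
quasi-convex} if it is $2\delta$-quasi-convex and its induced length metric exceeds
$d$ by at most $8\delta$.

\begin{definition}\label{def:family}
A \emph{relation family} is a nonempty set $\cQ$ of pairs $(H,Y)$, where
$Y\subseteq X$ is closed and strongly quasi-convex, and $H\le\Gamma$ is a nontrivial
subgroup acting cocompactly on $Y$. We require $\cQ$ to be a finite union of orbits
for the action $g(H,Y)=(gHg^{-1},gY)$. Its parameters are
\begin{align*}
 T&=\inf\{d(x,hx):x\in X,\ (H,Y)\in\cQ,\ 1\ne h\in H\},\\
 \Delta&=\sup\{\diam(Y_1^{+5\delta}\cap Y_2^{+5\delta}):
            (H_1,Y_1)\ne(H_2,Y_2)\text{ in }\cQ\},\\
 s&=\max\{[\Stab(Y):H]:(H,Y)\in\cQ\}.
\end{align*}
The family is \emph{$\lambda$-small} if $\max\{\Delta,\delta\}\le\lambda T$. We write
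$K$ for the normal subgroup generated by the groups $H$, and
$\pi\colon\Gamma\to\bar\Gamma=\Gamma/K$ for the quotient.
\end{definition}

Rescale $X$ by a positive factor and let $\rho>0$. The \emph{cone-off}
$(\dot X,\dot d)$ is obtained by attaching, for each $(H,Y)\in\cQ$, a hyperbolic cone
of radius $\rho$ along its base $Y$. It is a length space on which $\Gamma$ acts by
isometries, and its apices have distance $\rho$ from $X$. A path can enter or leave
a cone only through its base. For $x,x'\in X$ one has $\dot d(x,x')\le d(x,x')$, and
\begin{equation}\label{eq:sinh}
 d(x,x')\le\pi\sinh\bigl(\dot d(x,x')/2\bigr)\qquad\text{if }\dot d(x,x')<2\rho .
\end{equation}
See \cite[\S\S4--5]{Cou14}. Let $(\bar X,\bar d)$ be the length space
$K\backslash\dot X$.

\begin{theorem}[{\cite[Propositions~6.7 and~3.15]{Cou14}; see also
\cite[Theorem~4.12]{CSW25}}]\label{thm:sc}
There are universal constants $\delta_0,\delta_1,\Delta_0,\rho_0>0$ with the
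following property. Suppose that $\rho\ge\rho_0$ and that, in the rescaled metric,
$\delta\le\delta_0$, $\Delta\le\Delta_0$ and $T\ge10\pi\sinh\rho$. Then $\bar X$ is
$\delta_1$-hyperbolic. For every $x\in X$, the projection $\dot X\to\bar X$ maps the
open ball of radius $\rho/20$ about $x$ isometrically onto the corresponding ball of
$\bar X$.
\end{theorem}

\subsection{Statement of the estimate}
Define universal constants, in this order, by
\begin{gather*}
 \beta=2\delta_1+4,\qquad B=\pi\sinh(3\beta),\qquad R=B+2\beta+10,\qquad
 b=\pi\sinh R,\qquad L=2b+3,\\
 \rho=\max\{\rho_0,100L\},\qquad c_0=\frac1{10\pi\sinh\rho},\qquad
 \lambda_0=c_0\min\{\delta_0,\Delta_0,1/10\}.
\end{gather*}

\begin{theorem}[Norm comparison]\label{thm:comparison}
Let $\cQ$ be a $\lambda_0$-small relation family.
\begin{enumerate}[label=\textup{(\roman*)}]
\item No nontrivial element of $K$ has word length at most $c_0T$.
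\item If $F\ge0$ is supported in the ball of radius $c_0T$ of $\Gamma$, then
$\|\pi F\|_{\bar\Gamma}\le2sTq^{5\delta}\,\|F\|_\Gamma$.
\item If $f\ge0$ is supported in the ball of radius $r\le c_0T/2$ of $\Gamma$, then
\[
 \|\pi f\|_{\bar\Gamma}\le\exp\bigl(12c_0^{-1}\eps(\cQ)\,r\bigr)\,\|f\|_\Gamma .
\]
\end{enumerate}
\end{theorem}

For (ii), we cover $\bar\Gamma$ by charts, each modelled either on $\Gamma$ or on a
neighbourhood of one relator. Every short edge lies in a chart, and no point lies in
many charts. We first estimate convolution in a chart of the second kind, and then
construct the cover.

Until the end of the proof, $d$ is the word metric multiplied by $a=1/(c_0T)$, and
$|g|=d(1,g)$. The symbols $\delta,\Delta,T$ keep their unscaled values. We have
\[
 a\le a\delta\le1/10,\qquad a\Delta\le1/10,
\]
and Theorem~\ref{thm:sc} applies. It shows that
\begin{equation}\label{eq:kernel}
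 |k|\ge\rho/20>4L\qquad(1\ne k\in K),
\end{equation}
which proves (i).

We will use the following observation twice. Suppose that $m$ lies on a geodesic
$[x,z]$ of $X$. Then
\begin{equation}\label{eq:quad}
 d(m,x)\ge d(x,x')+1\ \text{ and }\ d(m,z)\ge d(z,z')+1
 \quad\Longrightarrow\quad(x'|z')_m\le2a\delta .
\end{equation}
Indeed, $0=(x|z)_m\ge\min\{(x|x')_m,(x'|z')_m,(z'|z)_m\}-2a\delta$, and the first and
third products are at least $1$.

\subsection{The neighbourhood of one relator}
If $\Omega$ is a subset of a right $\Gamma$-set and $\varphi\in\C\Gamma$, define an
operator on $\ell^2(\Omega)$ by the matrix
\[
 P^\Omega_\varphi(\omega,\omega')=\sum_{g:\ \omega g=\omega'}\varphi(g).
\]
Its norm is at most $\|\varphi\|_1$. If the action is free, it is a compression of a
multiple of the regular representation, so its norm is at most $\|\varphi\|_\Gamma$.

\begin{lemma}\label{lem:core}
Let $(H,Y)\in\cQ$, let $H\le H'\le K\cap\Stab(Y)$, and put
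\[
 \Omega=\{H'x: x\in\Gamma,\ d(x,Y)\le b\}\subseteq H'\backslash\Gamma .
\]
If $\varphi\ge0$ is supported in $\{|g|\le L\}$, then
$\|P^\Omega_\varphi\|\le(1+s^{1/4})\|\varphi\|_\Gamma$.
\end{lemma}
\begin{proof}
We first show that a long displacement occurs in at most $s$ matrix entries. Fix $g$
with $|g|>L$ and a geodesic $[1,g]$. Let $m_1,m_2$ be its points at distance $b+1$
from the two ends. Then $d(m_1,m_2)>1>a\Delta$. Suppose that $H'x$ and $H'xg$ lie in
$\Omega$. There are $y,y'\in x^{-1}Y$ within distance $b$ of $1$ and $g$
respectively. By \eqref{eq:quad} and quasi-convexity,
\[
 d(m_i,x^{-1}Y)\le(y|y')_{m_i}+2a\delta\le4a\delta\qquad(i=1,2).
\]
If $x_1$ is another such element, the definition of $\Delta$ forces
$x_1^{-1}Y=x^{-1}Y$. Hence $x_1\in\Stab(Y)x$, which leaves at most $s$ cosets $H'x_1$.

By \eqref{eq:kernel} and normality of $K$, distinct elements of length at most $2L$
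never contribute to the same entry. It follows that
\begin{equation}\label{eq:long}
 \|P^\Omega_\psi\|\le\|P^\Omega_\psi\|_{\mathrm{HS}}\le\sqrt s\,\|\psi\|_2
 \qquad\text{if $\psi$ is supported in }\{L<|g|\le2L\}.
\end{equation}

Let $U$ be the supremum of $\|P^\Omega_\varphi\|/\|\varphi\|_\Gamma$ over nonzero
$\varphi\ge0$ supported in $\{|g|\le L\}$. It is finite because this ball is finite.
For such a function $\varphi$, put $\psi=\varphi^**\varphi$. Write
$\psi=\psi_0+\psi_1$, where $\psi_0$ is the restriction to $\{|g|\le L\}$. We have
$(P^\Omega_\varphi)^*P^\Omega_\varphi\le P^\Omega_\psi$ entrywise. Therefore
\[
 \|P^\Omega_\varphi\|^2\le U\|\psi_0\|_\Gamma+\sqrt s\,\|\psi_1\|_2
 \le(U+\sqrt s)\|\psi\|_\Gamma=(U+\sqrt s)\|\varphi\|_\Gamma^2 .
\]
So $U^2\le U+\sqrt s$, which gives $U\le1+s^{1/4}$.
\end{proof}

\subsection{A cover of the quotient}
The charts are indexed by the $K$-orbits in $\Gamma\sqcup\cQ$. The next lemma says
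which charts contain a given point.

\begin{lemma}\label{lem:anchors}
There are subsets $\cL(x)\subseteq\Gamma\sqcup\cQ$, for $x\in\Gamma$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\cL(kx)=k\cL(x)$ for $k\in K$;
\item $|\cL(x)|\le Tq^{5\delta}$;
\item if $(H,Y)\in\cL(x)$, then $d(x,Y)\le b$;
\item if $d(x,x')\le1$, then $\cL(x)\cap\cL(x')\ne\varnothing$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\bar x\in\bar X$ for the image of $x$. Put $o=\bar1$ and
$h(x)=\bar d(\bar x,o)$. We make the following choices for one point of each
$K$-orbit in $\Gamma$ and extend them by translation, so that (a) holds.

If $h(x)\le R+2$, put into $\cL(x)$ the unique lift of $o$ at $\dot d$-distance less
than $\rho/20$ from $x$. This lift is an element of $K\subseteq\Gamma$.

If $h(x)\ge R+1$, choose a point $\bar p$ on an almost shortest path from $\bar x$ to
$o$, with
\[
 \bar d(\bar x,\bar p)=R,\qquad\bar d(\bar p,o)\le h(x)-R+1 .
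\]
Let $p\in\dot X$ be its lift with $\dot d(x,p)=R$. Apply each of the following rules
whose condition holds.
\begin{itemize}
\item If $p\notin X$, put into $\cL(x)$ the pair $(H,Y)$ whose cone contains $p$.
\item If $\dot d(p,X)\le2\beta$, choose $z\in\Gamma$ with $\dot d(p,z)\le2\beta+1$,
and a geodesic $[x,z]$ of $X$. Put into $\cL(x)$ all vertices within $d$-distance
$4a\delta$ of the initial segment of $[x,z]$ of length $5$.
\end{itemize}
In the second rule,
\begin{equation}\label{eq:far}
 d(x,z)\ge\dot d(x,z)\ge R-2\beta-1=B+9,
\end{equation}
so the initial segment exists. It has at most $5c_0T+1$ vertices. Since $T\ge10$ and
$c_0\le1/10$,
\[
 |\cL(x)|\le2+(5c_0T+1)q^{4\delta+1}\le Tq^{5\delta}.
\]
This is (b). In the first rule, every path from $x$ to $p$ meets $Y$. Hence
$\dot d(x,y)\le R+1$ for some $y\in Y$, and \eqref{eq:sinh} gives (c).

To prove (d), let $d(x,x')\le1$. If $h(x),h(x')\le R+2$, then the two chosen lifts of
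$o$ lie within $R+3<\rho/20$ of $x$, so they coincide.

Otherwise $h(x),h(x')\ge R+1$. Use primes for the choices made at $x'$. We have
$(\bar p|o)_{\bar x}\ge R-1/2$ and $(\bar p'|o)_{\bar x}\ge R-3/2$. Hyperbolicity of
$\bar X$ gives $(\bar p|\bar p')_{\bar x}\ge R-3/2-\delta_1$, and so
\[
 \bar d(\bar p,\bar p')\le R+(R+1)-2(R-3/2-\delta_1)=\beta .
\]
Both $p$ and $p'$ lie within $R+1$ of $x$, so Theorem~\ref{thm:sc} gives
$\dot d(p,p')\le\beta$.

If $\dot d(p,X)>\beta$, then $p$ and $p'$ lie in the same cone and outside $X$. The
corresponding pair belongs to both lists.

If $\dot d(p,X)\le\beta$, then the second rule applies at both $x$ and $x'$. We have
$\dot d(z,z')\le5\beta+2\le6\beta$, so $d(z,z')\le B$ by \eqref{eq:sinh}. Choose a
vertex $m\in[x,z]$ with $3\le d(x,m)\le3+a$. Then $m\in\cL(x)$, and
$d(m,z)\ge B+1$ by \eqref{eq:far}. By \eqref{eq:quad} and \eqref{eq:product}, some
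point $m'\in[x',z']$ satisfies $d(m,m')\le4a\delta$. As
$d(x',m')\le4+a+4a\delta\le5$, we also have $m\in\cL(x')$.
\end{proof}

\subsection{Proof of the estimate}
\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Part (i) was proved above. Let $K$ act diagonally on the left of
$(\Gamma\sqcup\cQ)\times\Gamma$. The orbit space is a right $\Gamma$-set under
$[\alpha,x]g=[\alpha,xg]$. Consider its subset
\[
 \Sigma=\{[\alpha,x]:\alpha\in\cL(x)\},
\]
which is well defined by Lemma~\ref{lem:anchors}(a). By (b), the fibres of the map
$\nu\colon\Sigma\to\bar\Gamma$, $[\alpha,x]\mapsto\pi(x)$, have at most
$Tq^{5\delta}$ elements.

Let $F\ge0$ be supported in the word ball of radius $c_0T$, that is, in
$\{|g|\le1\}$. The operator $P^\Sigma_F$ is a direct sum over the $\Gamma$-orbits.
For $\alpha\in\Gamma$ the orbit is free. For $\alpha=(H,Y)$ the orbit is
$H'\backslash\Gamma$, where $H'$ is the stabiliser of $\alpha$ in $K$. By (c), its
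intersection with $\Sigma$ is contained in the set $\Omega$ of Lemma~\ref{lem:core}.
Hence
\[
 \|P^\Sigma_F\|\le(1+s^{1/4})\|F\|_\Gamma\le2s\|F\|_\Gamma .
\]

By (d), for every $u\in\bar\Gamma$ and every $g$ with $|g|\le1$ there is
$\omega\in\nu^{-1}(u)$ with $\omega g\in\Sigma$. For nonnegative
$\xi,\zeta\in\ell^2(\bar\Gamma)$ we obtain
\begin{align*}
 \sum_{u\in\bar\Gamma}\sum_{g\in\Gamma}F(g)\,\zeta(u)\,\xi(u\pi(g))
 &\le\bigl\langle P^\Sigma_F(\xi\circ\nu),\zeta\circ\nu\bigr\rangle\\
 &\le2s\|F\|_\Gamma\cdot Tq^{5\delta}\|\xi\|_2\|\zeta\|_2 .
\end{align*}
This proves (ii).

For (iii) we may assume $r>0$. Put $n=\lfloor c_0T/(2r)\rfloor\ge c_0T/(4r)$, apply
(ii) to $F=(f^**f)^{*n}$, and take $2n$-th roots. The resulting factor has logarithm
\[
 \frac{\log(2sTq^{5\delta})}{2n}\le6\,\eps(\cQ)T\cdot\frac{2r}{c_0T}
 =12c_0^{-1}\eps(\cQ)\,r.\qedhere
\]
\end{proof}

From now on all lengths are word lengths again.

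\begin{corollary}[Strong convergence]\label{cor:strong}
Let $\pi_n\colon\Gamma\to\bar\Gamma_n$ be quotients of a fixed hyperbolic group by
$\lambda_0$-small families with $T_n\to\infty$ and $\log s_n=o(T_n)$. Then
$\|\pi_nx\|_{\bar\Gamma_n}\to\|x\|_\Gamma$ for every $x\in M_d(\C\Gamma)$.
\end{corollary}
\begin{proof}
The lower bound follows from \eqref{eq:moments} and Theorem~\ref{thm:comparison}(i).
Let $x$ be supported in the ball of radius $r\ge1$, and put
$k=\lfloor c_0T_n/(2r)\rfloor$. Apply Theorem~\ref{thm:comparison}(ii) to the absolute
value of each entry of $(x^*x)^k$. This gives
\[
 \|\pi_nx\|_{\bar\Gamma_n}^{2k}\le
 2d^2s_nT_nq^{5\delta}M_\Gamma(c_0T_n)\,\|x\|_\Gamma^{2k}.
\]
By Lemma~\ref{lem:rd}, the constant is $e^{o(k)}$.
\end{proof}

\begin{remark}
Some bound on $s$ is necessary. Take $\Gamma=F_2*\Z$, let $Y$ be the Cayley tree of
$F_2$, and let $H$ be a normal subgroup of finite index in $F_2$ without short
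elements. The orbit of $(H,Y)$ is $\lambda_0$-small. The Markov operator of $F_2$ has
norm $\sqrt3/2$ in $\Gamma$ and norm $1$ in $(F_2/H)*\Z$. Here $s$ is at least
exponential in $T$.
\end{remark}

\section{Gromov's monster groups}\label{sec:monsters}

\subsection{Iterated small cancellation}
\begin{theorem}\label{thm:limit}
Let $G=\varinjlim G_m$, where $G_m$ is $\delta_m$-hyperbolic and $G_{m+1}$ is its
quotient by a $\lambda_0$-small relation family $\cQ_m$. Suppose that
$\sum_m\eps(\cQ_m)<\infty$. Then $G$ is lacunary hyperbolic and has zero lower decay
rate. All its subgroups satisfy the Baum--Connes conjecture.
\end{theorem}
\begin{proof}
Write $T_m$ and $\eps_m$ for the parameters of $\cQ_m$. Since $\eps_m\to0$, we have
$T_m\to\infty$ and $\delta_m=o(T_m)$. There are infinitely many $m$ such that
$T_k\ge T_m$ for all $k\ge m$, and we restrict attention to these. By
Theorem~\ref{thm:comparison}(i), the kernel of $G_m\to G$ has no nontrivial element of
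length at most $c_0T_m$. So $G$ is lacunary hyperbolic.

Put $r_m=c_0T_m/2$, and let $f\ge0$ be supported in the ball of radius $r_m$ of $G$.
Choosing a shortest lift of each point of the support gives a function
$\tilde f\ge0$ on $G_m$, supported in the ball of radius $r_m$, with
$\|\tilde f\|_2=\|f\|_2$. Theorem~\ref{thm:comparison}(iii) applies to its image at
every stage $k\ge m$. Together with \eqref{eq:lsc}, it gives
\[
 \|f\|_G\le\exp\Bigl(12c_0^{-1}r_m\sum_{k\ge m}\eps_k\Bigr)M_{G_m}(r_m)\,\|f\|_2 .
\]
Nonnegative functions suffice to compute $M_G$. By Lemma~\ref{lem:rd},
\[
 \frac{\log M_G(r_m)}{r_m}\le12c_0^{-1}\sum_{k\ge m}\eps_k
 +\frac{3\bigl(\log(r_m+1)+7\delta_m\log q\bigr)}{2r_m}\longrightarrow0 .
\]
Theorem~\ref{thm:assembly} completes the proof.
\end{proof}

\subsection{The random construction}
A \emph{labelling} of a graph $\Theta$ assigns a letter of $S^{\pm1}$ to each oriented
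edge, with inverse letters on opposite orientations. In the \emph{random labelling}
the edges receive independent uniform labels. We write $\Gamma/\Theta$ for the
quotient of $\Gamma$ by the labels of all closed paths. The \emph{spectral radius} of
$\Gamma$ is the reduced norm of the Markov operator of $S^{\pm1}$.

\begin{construction}[{\cite{Gro03,AD08}; see \cite[\S1]{GS21}}]\label{constr:monster}
Fix a non-elementary torsion-free hyperbolic group $G_0$ with marking $S$. Fix an
expander consisting of connected $D$-regular graphs, $D\ge3$, whose girths tend to
infinity and whose diameters are at most $A$ times their girths. Subdivide each edge
into $j$ edges, and choose a subsequence $\Theta_1,\Theta_2,\dots$ of the subdivided
graphs. Label these graphs at random, and put
\[
 G_{m+1}=G_m/\Theta_{m+1},\qquad G=\varinjlim G_m .
\]
A statement holds for \emph{every sufficiently sparse} subsequence if it holds as
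soon as each girth exceeds a bound depending on the graphs chosen before it.
\end{construction}

The inductive step is the following. Part (i) is taken from the literature, and the
other two parts are proved in Appendix~\ref{app:random}.

\begin{proposition}\label{prop:step}
Given $|S|$, $D$, $A$ and $\kappa<1$, there is $j_0$ such that the following holds for
$j\ge j_0$. Let $\Gamma$ be a non-elementary torsion-free hyperbolic group with
marking $S$ and spectral radius at most $\kappa$. Let $\Theta$ run through the
subdivided graphs above, and put $\sigma=\girth\Theta$. With probability tending to
one as $\sigma\to\infty$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Gamma/\Theta$ is non-elementary, torsion-free and hyperbolic
\textup{(}\cite{AD08}, \cite[Theorem~7.10]{Cou14}, \cite[\S3]{GS21}\textup{)};
\item $\Gamma/\Theta$ is the quotient by a $\lambda_0$-small relation family with
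$s=1$ and $T\ge\sigma/C$, where $C$ depends only on $|S|$ and $\kappa$;
\item the fibres of a label-preserving map $V(\Theta)\to\Gamma/\Theta$ have at most
$|V(\Theta)|/\sigma$ elements.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:monster}
In Construction~\ref{constr:monster}, let $j$ be sufficiently large and let $\eta>0$.
For every sufficiently sparse subsequence, the following hold with probability at
least $1-\eta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $G$ is torsion-free and weakly contains the expander $(\Theta_m)$.
\item $G$ has zero lower decay rate.
\item Every subgroup of $G$ satisfies the Baum--Connes conjecture.
\end{enumerate}
\end{theorem}
\begin{proof}
As in \cite{AD08,GS21}, we obtain a uniform bound on spectral radii from a
non-elementary torsion-free hyperbolic quotient $P_0$ of $G_0$ with property (T).
Such a quotient exists by \cite{Ols93}. Property (T) gives $\kappa<1$ bounding the
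spectral radius of every infinite quotient of $P_0$. By \eqref{eq:moments}, it also
bounds the spectral radius of every marked group mapping onto such a quotient. Take
$j\ge j_0$ for this $\kappa$, and put $P_{m+1}=P_m/\Theta_{m+1}$, using the same
labellings. Then $G_m$ maps onto $P_m$.

Suppose that $\Theta_1,\dots,\Theta_m$ have been chosen. They have finitely many
labellings. Consider those for which $G_m$ and $P_m$ are non-elementary, torsion-free
and hyperbolic. Proposition~\ref{prop:step} applies to each of these finitely many
groups. So, if the girth of $\Theta_{m+1}$ is large enough, then conditionally on any
such labelling the following hold with probability at least $1-2^{-m-1}\eta$:
\begin{itemize}
\item the conclusions of Proposition~\ref{prop:step} hold for both $G_m$ and $P_m$;
\item the resulting family $\cQ_m$ in $G_m$ has $\eps(\cQ_m)\le2^{-m}$;
\item $c_0T_m\ge\diam\Theta_i$ for all $i\le m$.
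\end{itemize}
The last two conditions follow from $s=1$ and $T_m\ge\girth\Theta_{m+1}/C$.

With probability at least $1-\eta$ these conditions hold at every step.
Theorem~\ref{thm:limit} then gives (ii) and (iii). The group $G$ is torsion-free
because every $G_m$ is. By the third condition and Theorem~\ref{thm:comparison}(i),
the maps $V(\Theta_m)\to G_m$ and $V(\Theta_m)\to G$ have the same fibres. A fixed
subdivision of an expander is an expander, so Proposition~\ref{prop:step}(iii)
gives (i).
\end{proof}

Assertion (i) is Gromov's theorem. It implies that $G$ is not exact and fails the
Baum--Connes conjecture with suitable commutative coefficients \cite[\S7]{HLS02}.
If $G_0$ has property (T), then so does $G$.

\appendix
\section{Small cancellation for random labellings}\label{app:random}
We prove Proposition~\ref{prop:step}(ii) and (iii). For a path $p$ in a labelled
graph, let $w(p)\in\Gamma$ be the element spelled by its label, and let $|p|$ be its
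length.

\subsection{Constants}
Choose $\alpha\in(0,1]$ with $q^\alpha\le\kappa^{-1/2}$. Stability of local
quasi-geodesics \cite[Chapter~3]{CDP90} gives $C=C(\alpha)\ge1$ with the following
property. Let $l\ge\delta$, and let $\gamma$ be a $1$-Lipschitz path in a
$\delta$-hyperbolic geodesic space such that
\[
 d(\gamma(t),\gamma(t'))\ge\alpha|t-t'|-l\qquad\text{whenever }|t-t'|\le Cl .
\]
Then
\begin{equation}\label{eq:global}
 d(\gamma(t),\gamma(t'))\ge|t-t'|/C-Cl\qquad\text{for all }t,t',
\end{equation}
and each subpath is within Hausdorff distance $Cl$ of any geodesic joining its
endpoints. The constant is independent of $l$ and $\delta$, as one sees by rescaling
to $l=1$.

Next choose $0<\theta\le\lambda_0/C$, and then $\xi>0$ with
\[
 \xi\le\frac{\theta}{50C^2},\qquad\xi\le\frac{c_0}{3C},\qquad
 q^{16C\xi}\le\kappa^{-\theta/32}.
\]
We take $\alpha,C,\theta,\xi$ to be rational.

\begin{definition}
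A labelling of a finite connected graph $\Theta$ of girth $\sigma$ is \emph{good} for
$\Gamma$ if the following hold.
\begin{enumerate}[label=(G\arabic*),leftmargin=3em]
\item If $p$ is reduced and $\xi\sigma\le|p|\le\sigma/2$, then $|w(p)|\ge\alpha|p|$.
\item Let $p,p'$ be reduced paths with lengths in $[\theta\sigma/2,\sigma/2)$. Suppose
that $c\,w(p')=w(p)\,c'$ for some $c,c'\in\Gamma$ of length at most $8C\xi\sigma$. Then
$p$ and $p'$ have initial subpaths $p_1$ and $p_1'$ which end at the same vertex and
satisfy $c\,w(p_1')=w(p_1)$.
\end{enumerate}
\end{definition}

\subsection{Consequences of goodness}
\begin{lemma}\label{lem:good}
Let $\Gamma$ be $\delta$-hyperbolic, and let $\Theta$ have a good labelling and girth
$\sigma\ge30\delta/\xi$. Then $\Gamma/\Theta$ is the quotient by a $\lambda_0$-small
relation family with $s=1$ and $T\ge\sigma/C$. Two vertices of $\Theta$ whose distance
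lies in $[\xi\sigma,3\xi\sigma]$ have distinct images in $\Gamma/\Theta$.
\end{lemma}
\begin{proof}
Let $f$ be a label-preserving map from the universal cover of $\Theta$ to $X$, and let
$V$ be the vertex set of that cover. The map $f$ is equivariant for a homomorphism
$\pi_1\Theta\to\Gamma$. Call its image $H$.

By (G1), the stability statement applies with $l=2\xi\sigma$ to the image of every
geodesic of the cover. Each nontrivial element of $\pi_1\Theta$ translates its axis
by at least $\sigma$. By \eqref{eq:global}, its image has stable translation length at
least $\sigma/C$.

Let $Z$ be the union of all geodesics joining points of $f(V)$, and put
$Y=Z^{+20\delta}$. The set $Z$ is $6\delta$-quasi-convex, so $Y$ is strongly
quasi-convex and $Y^{+5\delta}$ is $2\delta$-quasi-convex \cite[\S2]{Cou14}. By
stability, every point of $Y^{+7\delta}$ is within $27\delta+Cl+1\le2Cl$ of $f(V)$. In
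particular $H$ acts cocompactly on $Y$. Let $\cQ$ be the orbit of $(H,Y)$. Its
quotient is $\Gamma/\Theta$, and $T\ge\sigma/C\ge\delta/\lambda_0$.

We claim that if $Y^{+5\delta}\cap gY^{+5\delta}$ has diameter greater than
$\theta\sigma$, then $g\in H$. By quasi-convexity, $Y^{+7\delta}\cap gY^{+7\delta}$
contains two points at distance exactly $\theta\sigma$. Choose $u,u',v,v'\in V$ such
that $f(u)$ and $gf(u')$ are within $2Cl$ of the first point, and $f(v)$ and $gf(v')$
are within $2Cl$ of the second. Let $p,p'$ be the projections to $\Theta$ of the
geodesics $[u,v]$ and $[u',v']$. By \eqref{eq:global}, their lengths lie between
\[
 \theta\sigma-4Cl\ge\theta\sigma/2\qquad\text{and}\qquad
 C(\theta\sigma+5Cl)<\sigma/2 .
\]
The elements $c=f(u)^{-1}gf(u')$ and $c'=f(v)^{-1}gf(v')$ have length at most
$4Cl=8C\xi\sigma$, and $c\,w(p')=w(p)\,c'$. By (G2) there are $y,y'\in V$ over the same
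vertex of $\Theta$ with $gf(y')=f(y)$. Hence $g\in H$, as claimed.

The claim gives $\Delta\le\theta\sigma\le\lambda_0T$. Since $Y$ is unbounded, it also
gives $\Stab(Y)=H$.

Finally, let $p$ be a geodesic of $\Theta$ with $\xi\sigma\le|p|\le3\xi\sigma$. Then
$w(p)\ne1$ by (G1), and $|w(p)|\le c_0T$. By Theorem~\ref{thm:comparison}(i), its image
in $\Gamma/\Theta$ is nontrivial.
\end{proof}

\subsection{The probability estimate}
\begin{lemma}\label{lem:prob}
In the setting of Proposition~\ref{prop:step}, let $j$ be sufficiently large in terms
of $|S|,D,A,\kappa$. Then the random labelling is good with probability tending to one.
\end{lemma}
\begin{proof}
Before subdivision the graph has at most $D^{A\sigma/j+1}$ vertices. For large
$\sigma$, the number of reduced paths of length at most $\sigma$ in $\Theta$ is
therefore at most $N=D^{(A+2)\sigma/j}$. Choose $j$ so large that
$N\le\kappa^{-\xi\sigma/4}$ and $N^2\le\kappa^{-\theta\sigma/32}$.

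A reduced path $p$ with $|p|<\sigma$ is simple, so its labels are independent. Hence
$w(p)$ takes any given value with probability at most $\kappa^{|p|}$. A given path
violates (G1) with probability at most
$q^{\alpha|p|}\kappa^{|p|}\le\kappa^{\xi\sigma/2}$. So (G1) fails with probability at
most $\kappa^{\xi\sigma/4}$.

For (G2), fix $p,p',c,c'$. The union of $p$ and $p'$ has fewer than $\sigma$ edges, so
it is a forest. Their intersection $r$ is therefore empty or a path. Suppose first
that $r$ has at most $\theta\sigma/4$ edges. Then $p$ has a subpath of length at least
$\theta\sigma/8$ sharing no edge with $p'$. Given all other labels, the equation in
(G2) determines the element spelled by this subpath. So the equation holds with
probability at most $\kappa^{\theta\sigma/8}$.

Otherwise write $p=p_1rp_2$ and $p'=p_1'r^{\pm1}p_2'$, and condition on all labels
outside $r$. With $w=w(r)$, the equation reads
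\[
 w^{-1}x\,w^{\pm1}=y,\qquad x=w(p_1)^{-1}c\,w(p_1'),\qquad y=w(p_2)\,c'\,w(p_2')^{-1}.
\]
For the negative sign it says $(xw^{-1})^2=xy$. Square roots in a torsion-free
hyperbolic group are unique, so there is at most one solution $w$. For the positive
sign and $x=1$, the conclusion of (G2) holds. For the positive sign and $x\ne1$, the
solutions lie in one coset of the centraliser of $x$, which is infinite cyclic. Let
$\tau>0$ be a lower bound for the stable translation lengths of nontrivial elements of
$\Gamma$. At most $2\sigma/\tau+1$ elements of this coset have length at most $\sigma$.

There are at most $N^2q^{16C\xi\sigma}\le\kappa^{-\theta\sigma/16}$ choices of
$p,p',c,c'$. So (G2) fails with probability at most
$(2\sigma/\tau+1)\kappa^{\theta\sigma/16}$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}\textup{(ii)} and \textup{(iii)}]
Part (ii) follows from Lemmas~\ref{lem:good} and~\ref{lem:prob}. Let $E$ be a fibre of
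$V(\Theta)\to\Gamma/\Theta$. By Lemma~\ref{lem:good}, every ball of radius
$3\xi\sigma/2$ in $\Theta$ meets $E$ in a set of diameter less than $\xi\sigma$.
Counting pairs at distance at most $3\xi\sigma/2$ with first point in $E$ gives
\[
 |E|\,\min_v|B(v,3\xi\sigma/2)|\le|V(\Theta)|\,\max_v|B(v,\xi\sigma)| .
\]
A ball of radius $t<\sigma/2$ has $(D-1)^{t/j}$ vertices, up to a factor depending only
on $j$ and $D$. So $|E|/|V(\Theta)|$ is exponentially small in $\sigma$.
\end{proof}

\section{A finitely presented example}\label{app:fp}
We use four known results.
\begin{enumerate}[label=(P\arabic*),leftmargin=3em]
\item Hyperbolic groups satisfy the Baum--Connes conjecture with coefficients
\cite{Laf12}.
\item The conjecture with coefficients passes to subgroups \cite{CE01}.
\item A countable group acting on a tree without inversions satisfies the conjecture
if all vertex and edge stabilisers do. The same is true of the conjecture with
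coefficients \cite{OO01a}, \cite[Part~I]{MV03}.
\item An extension satisfies the conjecture if its kernel does and its quotient is
torsion-free and satisfies the conjecture with coefficients \cite{OO01b,CE01}.
\end{enumerate}
The next proof inserts the Rips construction into Higman's embedding argument.

\begin{proposition}\label{prop:higman}
Let $G$ be a finitely generated, recursively presented, torsion-free group satisfying
the Baum--Connes conjecture. Then $G$ embeds in a finitely presented torsion-free
group satisfying the conjecture.
\end{proposition}
\begin{proof}
Write $G=F/N$ with $F$ free of finite rank. By Higman's theorem on benign subgroups
\cite{Hig61}, $F$ embeds in a finitely presented group $W_0$ which has a finitely
generated subgroup $J_0$ with $F\cap J_0=N$. The Rips construction \cite{Rip82} gives a
torsion-free hyperbolic group $W$ and a surjection $W\to W_0$ with finitely generated
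kernel. Lift $F$ to $W$, and let $J$ be the preimage of $J_0$. Then $J$ is finitely
generated and $F\cap J=N$.

The HNN extension $W_1=\langle W,t\mid t^{-1}xt=x,\ x\in J\rangle$ is finitely
presented and torsion-free. By (P1)--(P3), it and its subgroups satisfy the conjecture
with coefficients. By (P4), $W_1\times G$ satisfies the conjecture.

The subgroup $U=\langle F,t^{-1}Ft\rangle$ of $W_1$ is the amalgam $F*_NF$. Let
$\phi\colon U\to G$ be the quotient map on the first factor and trivial on the second.
Put
\[
 E=\bigl\langle W_1\times G,\ z\ \bigm|\ z^{-1}(u,1)z=(u,\phi(u)),\ u\in U\bigr\rangle .
\]
This HNN extension is torsion-free and contains $G$. It satisfies the conjecture by
(P3). It is finitely presented by Higman's rope trick \cite[\S IV.7]{LS77}. Indeed, it
suffices to impose the displayed relations on a finite generating set of $U$. For
$w\in N$ we have $w=t^{-1}wt$ in $W_1$, and conjugating this equality by $z$ yields the
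relator $w$ of $G$.
\end{proof}

\begin{theorem}\label{thm:fp}
There is a finitely presented torsion-free group which weakly contains an expander and
satisfies the Baum--Connes conjecture.
\end{theorem}
\begin{proof}
Weak containment of an expander passes to finitely generated overgroups. By
Proposition~\ref{prop:higman}, it suffices to make the choices in the proof of
Theorem~\ref{thm:monster} recursive.

Take $G_0=P_0$ with property (T). Take a computable expander, for example the Cayley
graphs of $\mathrm{SL}_2(\Z/p)$ recalled in \cite[\S2]{GS21}. Papasoglu's procedure
\cite{Pap96} halts exactly on finite presentations of hyperbolic groups, and returns a
hyperbolicity constant. Given this constant, one can solve the word problem and decide
whether the group is torsion-free. A torsion-free hyperbolic group is non-elementary
exactly when its generators do not all commute.

Suppose that $G_m$ and $\delta_m$ have been computed. Goodness of a labelling is a
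finite list of instances of the word problem in $G_m$. By Lemma~\ref{lem:good}, for
good labellings a computable lower bound on $\sigma$ ensures that
$\eps(\cQ_m)\le2^{-m}$ and that $c_0T_m\ge\diam\Theta_i$ for $i\le m$. Run through all
good labellings of graphs whose girth exceeds this bound and $m$. Test in parallel
whether the quotient is non-elementary, torsion-free and hyperbolic, and whether
Proposition~\ref{prop:step}(iii) holds. By Proposition~\ref{prop:step} and
Lemma~\ref{lem:prob}, some test succeeds. Let $\Theta_{m+1}$ be the first labelled
graph found.

The limit group is recursively presented. It satisfies at every step the conditions
used in the proof of Theorem~\ref{thm:monster}, and hence the conclusions of that
theorem.
\end{proof}

\begin{thebibliography}{BGW16}
\bibitem[AFS26]{AFS26} V.~Alekseev and M.~Finn-Sell, \emph{Controlled analytic properties and the Baum--Connes conjecture}, arXiv:2611.36244.
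\bibitem[AD08]{AD08} G.~Arzhantseva and T.~Delzant, \emph{Examples of random groups}, preprint, 2008.
\bibitem[BEL08]{BEL08} A.~Bartels, S.~Echterhoff and W.~L\"uck, \emph{Inheritance of isomorphism conjectures under colimits}, in: $K$-theory and noncommutative geometry, Eur. Math. Soc., 2008.
\bibitem[BGW16]{BGW16} P.~Baum, E.~Guentner and R.~Willett, \emph{Expanders, exact crossed products, and the Baum--Connes conjecture}, Ann. $K$-Theory \textbf{1} (2016).
\bibitem[CE01]{CE01} J.~Chabert and S.~Echterhoff, \emph{Permanence properties of the Baum--Connes conjecture}, Doc. Math. \textbf{6} (2001).
\bibitem[Cha93]{Cha93} C.~Champetier, \emph{Cocroissance des groupes \`a petite simplification}, Bull. London Math. Soc. \textbf{25} (1993).
\bibitem[CR05]{CR05} I.~Chatterji and K.~Ruane, \emph{Some geometric groups with rapid decay}, Geom. Funct. Anal. \textbf{15} (2005).
\bibitem[CDP90]{CDP90} M.~Coornaert, T.~Delzant and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
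\bibitem[Cou14]{Cou14} R.~Coulon, \emph{On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. \textbf{24} (2014); arXiv:1302.6933.
\bibitem[CSW25]{CSW25} R.~Coulon, A.~Sisto and H.~Wilton, \emph{Power quotients of surface groups and mapping class groups}, arXiv:2507.13701.
\bibitem[DG08]{DG08} T.~Delzant and M.~Gromov, \emph{Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. \textbf{1} (2008).
\bibitem[FS14]{FS14} M.~Finn-Sell, \emph{On the Baum--Connes conjecture for Gromov monster groups}, arXiv:1401.6841.
\bibitem[FS19]{FS19} M.~Finn-Sell, \emph{Controlled analytic properties and the quantitative Baum--Connes conjecture}, arXiv:1908.02131.
\bibitem[Gro03]{Gro03} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003).
\bibitem[GS21]{GS21} D.~Gruber and A.~Sisto, \emph{Divergence and quasi-isometry classes of random Gromov's monsters}, Math. Proc. Cambridge Philos. Soc. \textbf{171} (2021); arXiv:1805.04039.
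\bibitem[Hig61]{Hig61} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A \textbf{262} (1961).
\bibitem[HLS02]{HLS02} N.~Higson, V.~Lafforgue and G.~Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002).
\bibitem[Laf02]{Laf02} V.~Lafforgue, \emph{$K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes}, Invent. Math. \textbf{149} (2002).
\bibitem[Laf12]{Laf12} V.~Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. \textbf{6} (2012).
\bibitem[LM22]{LM22} L.~Louder and M.~Magee, \emph{Strongly convergent unitary representations of limit groups}, arXiv:2210.08953.
\bibitem[LS77]{LS77} R.~Lyndon and P.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.
\bibitem[MTY26]{MTY26} Q.~Ma, S.~Tiwari and G.~Yu, \emph{Decay rate and the Baum--Connes conjecture for high rank cocompact lattices}, arXiv:2612.24252.
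\bibitem[MY02]{MY02} I.~Mineyev and G.~Yu, \emph{The Baum--Connes conjecture for hyperbolic groups}, Invent. Math. \textbf{149} (2002).
\bibitem[MV03]{MV03} G.~Mislin and A.~Valette, \emph{Proper group actions and the Baum--Connes conjecture}, Birkh\"auser, 2003.
\bibitem[Oll05]{Oll05} Y.~Ollivier, \emph{Cogrowth and spectral gap of generic groups}, Ann. Inst. Fourier \textbf{55} (2005).
\bibitem[Ols93]{Ols93} A.~Yu.~Ol'shanski\u{\i}, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. \textbf{3} (1993).
\bibitem[OOS09]{OOS09} A.~Yu.~Ol'shanski\u{\i}, D.~Osin and M.~Sapir, \emph{Lacunary hyperbolic groups}, Geom. Topol. \textbf{13} (2009).
\bibitem[OAI26]{OAI26} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, 2026.
\bibitem[Osa20]{Osa20} D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020).
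\bibitem[OO01a]{OO01a} H.~Oyono-Oyono, \emph{Baum--Connes conjecture and group actions on trees}, $K$-Theory \textbf{24} (2001).
\bibitem[OO01b]{OO01b} H.~Oyono-Oyono, \emph{Baum--Connes conjecture and extensions}, J. Reine Angew. Math. \textbf{532} (2001).
\bibitem[Pap96]{Pap96} P.~Papasoglu, \emph{An algorithm detecting hyperbolic groups}, in: Geometric and computational perspectives on infinite groups, Amer. Math. Soc., 1996.
\bibitem[Rip82]{Rip82} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982).
\bibitem[WY12]{WY12} R.~Willett and G.~Yu, \emph{Higher index theory for certain expanders and Gromov monster groups, I}, Adv. Math. \textbf{229} (2012).
\end{thebibliography}
\end{document}
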